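\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}\newcommand{\Q}{\mathcal Q}
\newcommand{\KR}{\mathcal R}\newcommand{\W}{\mathcal W}
\newcommand{\gd}{\mathfrak g}\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{The number of critical points of a Gaussian field:\\ analytic pressure without summable correlations}
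\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $N(A)$ be the number of critical points of a stationary Gaussian field in a bounded set $A\subset\R^d$. For a broad class of fields, in every dimension, we prove that $\E e^{zN(A)}$ is finite and has no zeros in a complex disc that does not depend on $A$. Consequently the $p$-th cumulant in a box is at most $C^pp!$ times the volume, the pressure is analytic, and Cram\'er's expansion holds up to deviations of volume order. The only hypothesis is a two-sided bound on the spectral density, which need not be continuous. In particular the covariance need not be integrable. The class contains the Bargmann--Fock field, rational quadratic fields of large enough exponent, and band-limited fields with soft spectral edges. The same results hold for nodal volumes in every codimension.
\end{abstract}

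\section{Introduction}

The Kac--Rice formula expresses the moments of the number of critical points of a Gaussian field as integrals that are singular on the diagonal \cite{AW}. In dimension $d\ge2$ these singularities long restricted the theory to moments of order at most three \cite{BMM}. Gass and Stecconi \cite{GS}, and independently Ancona and Letendre \cite{AL}, proved that all moments are finite for smooth non-degenerate fields. The four authors then showed in \cite{AGLS} that, for each fixed $p$, the $p$-th cumulant in a large domain is asymptotic to a constant times the volume, provided the covariance and its derivatives are in $L^{p/(p-1)}$, in a locally uniform sense.

These proofs rely on compactness and do not control the constants as $p$ grows. They yield central limit theorems and polynomial concentration, but they do not reach the Laplace transform, which governs the law away from its centre. Exponential estimates are known in special situations. Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ} proved exponential concentration for the zeros of analytic processes on the line with integrable covariance. Priya \cite{Pr} obtained overcrowding estimates in codimension one, and Hegde \cite{He} estimated the probability that a ball contains no critical point. We are not aware of a published proof that the number of critical points of the planar Bargmann--Fock field in a square has any exponential moment.

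Here we sum the whole cumulant series. There are two obstacles. First, an analytic field is determined by its restriction to any ball, so a large group of nearby critical points affects the field far away. Clustering estimates such as those of \cite{NS,AGLS} handle only a fixed number of points. Second, the usual convergence criteria for cluster expansions \cite{KP,PU} require absolutely summable interactions. We overcome both. For our fields the covariance may fail to be in $L^q$ for every $q<2$, in which case \cite{AGLS} does not give a volume-order bound even for the third cumulant.

\subsubsection*{Organization of the paper}
The rest of the introduction contains the statements and an outline of the argument. Section~\ref{s:interp} is about interpolation at arbitrarily many points. Section~\ref{s:bezout} proves exponential integrability. Section~\ref{s:polymer} proves an abstract non-vanishing theorem for polymer gases, and can be read on its own. The proofs are completed in Section~\ref{s:proof}.

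\subsection{Statement of the main results}

Throughout, $f$ is a centred stationary real Gaussian field on $\R^d$, $d\ge1$, with spectral density $\rho$:
\[\E f(x)f(x')=\int e^{i(x-x')\cdot\xi}\rho(\xi)\,d\xi .\]
We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Constants depend only on the law of the field unless we say otherwise. A \emph{unit cube} is a set $j+[0,1)^d$ with $j\in\Z^d$, and $|A|$ is the volume of $A$. A \emph{test function} is a bounded measurable $h:\R^d\to\C$ with compact support. We put $\|h\|_*=\sum_Q\sup_Q|h|$, the sum being over unit cubes, and $\nu(h)=\int h\,d\nu$.

\subsubsection{The two main theorems}

A smooth function $\psi$ on an open convex set $D\subset\R^d$ is \emph{self-concordant} if $\nabla^2\psi>0$, if $\psi\to+\infty$ at every point of $\partial D$, and if $|\nabla^3\psi[v,v,v]|\le C(\nabla^2\psi[v,v])^{3/2}$ on $D$ for all $v$.

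\begin{definition}
For an even self-concordant $\psi$, let $\rho_\psi=e^{-\psi}(\det\nabla^2\psi)^{-1/2}\mathbf 1_D$. A measurable spectral density $\rho$ is \emph{admissible} if $\rho\asymp\rho_\psi$ almost everywhere for some such $\psi$.
\end{definition}

\begin{definition}
A random measure $\nu$ on $\R^d$ is \emph{uniformly zero-free} if there are $\varepsilon,C>0$ and a functional $\Psi$ with $\Psi(0)=0$ such that, for all test functions $h,h'$ of supremum norm less than $\varepsilon$, the variable $e^{\nu(h)}$ is integrable and
\[\E e^{\nu(h)}=e^{\Psi(h)},\qquad |\Psi(h)-\Psi(h')|\le C\|h-h'\|_* .\]
\end{definition}

\begin{theorem}\label{t:crit}
If $\rho$ is admissible, the counting measure of the critical points of $f$ is uniformly zero-free.
\end{theorem}

\begin{theorem}\label{t:vol}
Let $\rho$ be admissible, let $1\le k\le d$, and let $f_1,\dots,f_k$ be independent copies of $f$. Then the $(d-k)$-dimensional volume measure of $\{f_1=\dots=f_k=0\}$ is uniformly zero-free.
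\end{theorem}

\subsubsection{Cumulants and large deviations}

The following estimates have the same form as those for a sum of independent bounded variables, one for each unit cube. We write $\kappa$ for the joint cumulant.

\begin{corollary}\label{c:main}
Let $\nu$ be as in Theorem~\ref{t:crit} or~\ref{t:vol}, and let $N_R=\nu([0,R)^d)$ for integers $R\ge1$.
\begin{enumerate}
\item[(i)] For all $p\ge1$ and all test functions $h_1,\dots,h_p$,
\[|\kappa(\nu(h_1),\dots,\nu(h_p))|\le C^p\,p!\,\|h_1\|_*\|h_2\|_\infty\cdots\|h_p\|_\infty .\]
\item[(ii)] For every finite union $A$ of unit cubes and every $t>0$,
\[\PP\big(|\nu(A)-\E\nu(A)|\ge t\big)\le2\exp\big(-c\min(t^2/|A|,\,t)\big).\]
\item[(iii)] The pressure $P(z)=\lim_R R^{-d}\log\E e^{zN_R}$ exists and is holomorphic near $0$.
\item[(iv)] Assume $P''(0)>0$, which always holds for critical points. Let $\widetilde N_R$ be the standardized version of $N_R$ and $\mathcal N$ a standard normal variable. Their Kolmogorov distance is $O(R^{-d/2})$. Uniformly in $0\le x\le cR^{d/2}$,
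\[\PP(\widetilde N_R\ge x)=\PP(\mathcal N\ge x)\,e^{L_R(x)}\Big(1+O\big((1+x)R^{-d/2}\big)\Big),\]
where $L_R(x)=O(x^3R^{-d/2})$ is the Cram\'er series of $\widetilde N_R$. For $a$ slightly larger than $P'(0)$ we have $R^{-d}\log\PP(N_R\ge aR^d)\to-I(a)$, where $I$ is analytic and strictly convex near $P'(0)$. The analogous statements hold for lower tails.
\end{enumerate}
\end{corollary}

\subsubsection{Application to Bargmann--Fock and other fields}

We check in Section~\ref{s:ex} that every even measurable $\rho$ satisfying one of the following bounds, with $a>0$, is admissible:
\begin{enumerate}
\item[(a)] $\rho(\xi)\asymp(1+|\xi|)^\gamma e^{-a|\xi|^\beta}$, where $\beta>1$ and $\gamma\in\R$;
\item[(b)] $\rho(\xi)\asymp(1+|\xi|)^\gamma e^{-a|\xi|}$, where $\gamma>(d+1)/2$;
\item[(c)] $\rho(\xi)\asymp(1-|\xi|^2)_+^\gamma$, where $\gamma>(d+1)/2$.
\end{enumerate}
The Bargmann--Fock field belongs to (a). The covariance $(1+|x|^2)^{-s}$ belongs to (b) when $s>d+1$. The fields in (c) are band-limited. In each case one may multiply $\rho$ by any even measurable function with values in $[1,2]$. For instance, $\rho=e^{-|\xi|^2/2}(1+\mathbf 1_{|\xi|<1})$ is admissible, and its covariance is not integrable.

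\begin{remark}
Admissible densities are bounded, and boundedness cannot simply be dropped. Let $f$ be smooth with $\rho(\xi)\to\infty$ as $\xi\to0$, and let $k=1$. Take $u=\chi(\cdot/R)$, where $\chi\ne0$ is a real band-limited Schwartz function. Its Cameron--Martin norm satisfies $\|u\|^2=o(R^d)$. By Kac--Rice, adding $u$ to $f$ lowers $\E N_R$ by at least $cR^d$ for large $R$. The entropy inequality gives $\log\E e^{-t(N_R-\E N_R)}\ge ctR^d-o(R^d)$ for every $t>0$, which is incompatible with (i).

Our theorems do not cover Berry's monochromatic wave, which has no spectral density, or the sharp cutoff $\gamma=0$ in (c). The proof also uses the invariance of $\nu$ under $f\mapsto-f$, so it does not treat local maxima separately.
\end{remark}

\subsection{Heuristic of proof}

Expand $\E e^{\nu(h)}$ as a series of Kac--Rice integrals over finite sets $X\subset\R^d$. The field extends holomorphically to a tube in $\C^d$. Conditioning on its jets at $X$ changes its variance substantially only on a part of this tube, which we call the \emph{shadow} of $X$. The shadow may reach far from $X$. However, the conditioning has rank $O(\#X)$, so the shadow has volume $O(\#X)$. We use this fact twice.

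First, it replaces B\'ezout's theorem, which is the source of finiteness in \cite{GS}. Outside the shadow the conditioned field is non-degenerate, and the zeros inside are counted by a boundary integral. So $n$ prescribed zeros create only $O(n)$ further zeros on average. This gives exponential moments.

Second, sets with disjoint shadows can be interpolated independently at bounded cost. Splitting $X$ into such sets turns the series into a gas of polymers whose excluded volume is linear in their number of points.

The polymers still interact through the covariance, which is bounded as an operator but not summable. Since $\nu$ is even in $f$, each polymer is a mixture of centred Gaussian weights, and the interaction becomes a determinant. Its logarithmic derivatives are bounded on a complex domain using operator norms alone. The Schwarz--Pick lemma converts this bound into the summability that an inductive argument needs.

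\subsection{A general statement}

The second and third steps apply to many more fields.

\begin{theorem}\label{t:gen}
Assume that $\int|\xi|^8\rho<\infty$ and that $\rho\asymp\sigma*\rho_\psi$, where $\psi$ is even and self-concordant and $\sigma\neq0$ is a finite positive measure. Let $\nu$ be the counting measure of critical points of $f$, or the volume measure of the common zeros of $k\le d$ independent copies. Then $\nu$ is uniformly zero-free if and only if, for some $t,C>0$,
\begin{equation}\label{e:exp}
\E e^{t\nu(A)}\le C^{|A|}\qquad\text{for every finite union $A$ of unit cubes.}
\end{equation}
\end{theorem}

The comparison hypothesis holds whenever $\rho(\xi+\eta)\asymp\rho(\xi)$ uniformly for $|\eta|\le1$, with $\sigma=\rho\,d\xi$ and $\psi=|\xi|^2$. It therefore covers sufficiently smooth Mat\'ern fields. For admissible densities we prove \eqref{e:exp} in Section~\ref{s:bezout}.

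\section{Multivariate interpolation}\label{s:interp}

In this section and the next, $\rho\asymp\rho_\psi$, except where indicated.

\subsection{A Bergman space}

We use two facts about a self-concordant $\psi$ \cite[Thms.~2.1.1 and 2.4.1]{NN}. Its Legendre transform $\psi^*$ is self-concordant on the open convex set $\nabla\psi(D)$. Also, there is $r_0>0$ such that each \emph{Dikin ellipsoid} $\{\xi+v:\nabla^2\psi(\xi)[v,v]\le r_0^2\}$ lies in $D$, and on it $\frac14\nabla^2\psi(\xi)\le\nabla^2\psi\le4\nabla^2\psi(\xi)$.

Put $\varphi(y)=\psi^*(2y)$ on $\Omega=\frac12\nabla\psi(D)$, and take $r_0$ valid for $\varphi$ as well. Let $T=\R^d+i\Omega$. We write $z=x+iy$ and regard $\varphi$ as a plurisubharmonic function on $T$. Set $M_z=\frac{r_0}{100}\nabla^2\varphi(y)^{-1/2}$ and give $T$ the Hermitian metric $|M_z^{-1}dz|^2$, a constant multiple of $i\partial\bar\partial\varphi$. Distances and balls $B(z,r)$ in $T$ refer to this metric.

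In the chart $w\mapsto z+M_zw$, $|w|\le100$, lengths are within a factor $2$ of Euclidean lengths. Hence $T$ is complete, and a ball of radius $R$ contains at most $C(R,r)$ points at mutual distances at least $r$. Summing bump functions in these charts and composing with a fixed function gives, for each bounded $E\subset T$, a \emph{cutoff} of $E$. By this we mean a smooth $\chi:T\to[0,1]$, equal to $1$ near $\overline E$ and compactly supported in $\{\dist(\cdot,E)<2\}$, whose first two derivatives in the charts are bounded independently of $E$.

Write $\|u\|_U^2=\int_U|u|^2e^{-\varphi}\,dV$, with $dV$ the Lebesgue measure. Let $\A$ be the Hilbert space of holomorphic functions on $T$ with $\|u\|_T<\infty$. For holomorphic $u$ define
\[u_z(w)=\det(M_z)\,u(z+M_zw)\exp\big(-\tfrac12\varphi(y)+\tfrac i2\nabla\varphi(y)\cdot M_zw\big).\]
By Taylor's formula, $|u_z|^2dV(w)\asymp|u|^2e^{-\varphi}dV$ on the chart. Cauchy's estimates give
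\begin{equation}\label{e:cauchy}
|\partial^\alpha u_z(0)|\lesssim\|u\|_{B(z,1)}\qquad(|\alpha|\le2).
\end{equation}

\begin{lemma}\label{l:berg}
The field $f$ extends holomorphically to $T$. Its Cameron--Martin space consists of the elements of $\A$ that are real on $\R^d$, with equivalent norms. Uniformly in $z\in T$, we have $\E|f_z(w)|^2\lesssim1$ for $|w|\le50$, and the Hermitian covariance matrix of $(f_z(0),\nabla f_z(0))$ is comparable to the identity.
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem for tubes, $\A$ consists of the functions $\int e^{iz\cdot\xi}\hat u(\xi)\,d\xi$ for which
\[\|u\|_T^2=(2\pi)^d\int|\hat u|^2\mathcal L<\infty,\qquad\mathcal L(\xi)=\int_\Omega e^{-2y\cdot\xi-\varphi(y)}dy .\]
For $\xi\in D$, the convex function $2y\cdot\xi+\varphi(y)$ has minimum $-\psi(\xi)$, with Hessian $4\nabla^2\psi(\xi)^{-1}$ at the minimizer. It is within $O(1)$ of its minimum on the Dikin ellipsoid there, and by convexity it grows at least linearly outside, in the norm of that ellipsoid. So $\mathcal L\asymp1/\rho_\psi$ on $D$. For $\xi\notin\overline D$ this convex function is unbounded below, and $\mathcal L(\xi)=\infty$. The squared Cameron--Martin norm is $\int|\hat u|^2/\rho$, which identifies the two spaces.

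Now $\E|f_z(w)|^2$ is comparable to the squared norm of the functional $u\mapsto u_z(w)$ on $\A$. This is $O(1)$ for $|w|\le 50$, by the mean value inequality. The expansion of $f$ in an orthonormal basis therefore converges to a holomorphic function on $T$. Cauchy's estimates bound the covariance matrix from above.

For the lower bound put $\xi_y=-\frac12\nabla\varphi(y)$. For $(c_0,c)\in\C^{1+d}$,
\[\E|c_0f_z(0)+c\cdot\nabla f_z(0)|^2=\det(M_z)^2e^{-\varphi(y)}\int|c_0+ic\cdot M_z(\xi-\xi_y)|^2e^{-2y\cdot\xi}\rho(\xi)\,d\xi .\]
The function $-2y\cdot\xi-\psi(\xi)$ attains its maximum $\varphi(y)$ at $\xi_y$, where $\nabla^2\psi\asymp M_z^2$. So $e^{-2y\cdot\xi}\rho\asymp e^{\varphi(y)}/\det M_z$ on the Dikin ellipsoid at $\xi_y$. Restrict the integral to this ellipsoid and substitute $\eta=M_z(\xi-\xi_y)$. The result is $\gtrsim|c_0|^2+|c|^2$.
\end{proof}

Since $\Omega$ is a neighbourhood of $0$, the relation $\rho\asymp1/\mathcal L$ also gives $\rho(\xi)\lesssim e^{-c|\xi|}$. Let $K=\sum|e_j|^2$, where $(e_j)$ is an orthonormal basis of $\A$. The lemma and Cauchy's estimates give
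\begin{equation}\label{e:K}
\det(M_z)^2e^{-\varphi(y)}K(z)\asymp1,\qquad i\partial\bar\partial\log K\lesssim i\partial\bar\partial\varphi .
\end{equation}

\subsection{Shadows and clusters}

Choose $C_0$ such that $C_0\varphi-\log K$ is plurisubharmonic, and so is $C_0\varphi-\chi\log2$ for every cutoff $\chi$. Fix an integer $N_0\ge2C_0(d+2)$ and a maximal $1$-separated set $\Q\subset T$. Two points of $\Q$ are \emph{adjacent} if their distance is less than $5$. This graph has bounded degree.

For a finite $X\subset\R^d$, let $I_X\subset\A$ consist of the functions whose derivatives of order less than $N_0$ vanish on $X$. Let $(e_j)$ be an orthonormal basis of $I_X^\perp$, and put $b_X=\sum|e_j|^2/K$. Then $0\le b_X\le1$ and $b_X=1$ on $X$. The function $K(1-b_X)$ is the partial Bergman kernel of $I_X$; compare \cite{RS}.

\begin{definition}
Let $E_X$ be the union of the connected components of $\{b_X>1/2\}$ that meet $X$. The \emph{shadow} of $X$ is $S(X)=\{q\in\Q:\dist(q,E_X)<3\}$. A non-empty $X$ is a \emph{cluster} if it has no partition into two or more blocks with pairwise disjoint shadows.
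\end{definition}

\begin{lemma}\label{l:shadow}
The shadow increases with $X$, and $\#S(X)\lesssim\#X$. Every finite set has exactly one partition into clusters with pairwise disjoint shadows. The shadow of a cluster is connected.
\end{lemma}

\begin{proof}
The function $b_X$ increases with $X$, and hence so does $S(X)$. If $q\in S(X)$, then \eqref{e:cauchy} and \eqref{e:K} give $\sum_j\|e_j\|^2_{B(q,4)}\gtrsim1$. These balls have bounded overlap, and $\dim I_X^\perp\le N_0^d\,\#X$. This bounds $\#S(X)$.

Call a partition \emph{separated} if its blocks have disjoint shadows. By monotonicity, the common refinement of two separated partitions is separated. So is the partition obtained by replacing a block with a separated partition of that block. Thus there is a finest separated partition, and it is the only one whose blocks are clusters.

For each $x\in X$ choose $q(x)\in\Q$ at distance less than $1$ from $x$. Let $Y\subset X$. Each point of $S(Y)$ is joined within $S(Y)$ to some $q(x)$ with $x\in Y$: follow the points of $\Q$ along a path in $E_Y$. Now partition $X$ according to the component of $S(X)$ that contains $q(x)$. The shadow of each block lies in the corresponding component, so this partition is separated. For a cluster there is one block, and $S(X)$ is connected.
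\end{proof}

\subsection{Interpolation on sets with disjoint shadows}

We use H\"ormander's theorem in the following form \cite[Ch.~VIII, \S6]{De}. If $\Phi-\varphi/2$ is plurisubharmonic on the convex domain $T$, and $\alpha$ is a $\bar\partial$-closed $(0,1)$-form with $\int|\alpha|^2e^{-\Phi}dV<\infty$, then $\bar\partial g=\alpha$ has a solution with $\int|g|^2e^{-\Phi}dV\lesssim\int|\alpha|^2e^{-\Phi}dV$. Here $|\alpha|$ is measured in the metric of $T$. Interpolation by means of singular weights is classical \cite{BO}. We build the weight from $b_X$, so that no separation or density condition is needed within $X$.

\begin{lemma}\label{l:ext}
Let $X_1,\dots,X_r$ have pairwise disjoint shadows. Then the sets $U_j=\{\dist(\cdot,E_{X_j})<2\}$ are disjoint. For each holomorphic $u$ on $U=\bigcup U_j$ there is $\tilde u\in\A$ with the same $2$-jets as $u$ on $\bigcup X_j$, and with $\|\tilde u\|_T\lesssim\|u\|_U$.
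\end{lemma}

\begin{proof}
A point of $\Q$ within distance $1$ of $U_i\cap U_j$ would lie in both shadows, so the $U_j$ are disjoint. Write $E_j=E_{X_j}$ and $b_j=b_{X_j}$, and let $\chi_j$ be a cutoff of $E_j$. Define
\[v_j=\log(1-b_j)\ \text{ on }E_j,\qquad v_j=\max\big(\log(1-b_j),\,-\chi_j\log2\big)\ \text{ off }E_j .\]
Both expressions equal $-\log2$ on $\partial E_j$, so $v_j:T\to[-\infty,0]$ is continuous. It vanishes outside the support of $\chi_j$, and it is at least $-\log2$ off $E_j$.

We claim that $v_j+C_0\varphi$ is plurisubharmonic. It dominates the plurisubharmonic function
\[\log(1-b_j)+C_0\varphi=\log\big(K(1-b_j)\big)+(C_0\varphi-\log K),\]
so the sub-mean inequality holds at each point where the two agree. Near any other point it equals $C_0\varphi-\chi_j\log2$. This proves the claim.

The $v_j$ have disjoint supports. By the choice of $N_0$, the weight $\Phi=\varphi+\frac{d+2}{N_0}\sum v_j$ therefore satisfies H\"ormander's hypothesis. Moreover $\Phi\le\varphi$, and $\Phi\le2(d+2)\log|z-x|+O(1)$ near each $x\in\bigcup X_j$. Let $\chi=\sum\chi_j$. On the support of $\bar\partial\chi$ we have $e^{-\Phi}\asymp e^{-\varphi}$. So $\bar\partial g=u\,\bar\partial\chi$ has a solution with $\int|g|^2e^{-\Phi}dV\lesssim\|u\|_U^2$. Near each $x\in\bigcup X_j$, the function $g$ is holomorphic and $|g|^2|z-x|^{-2d-4}$ is integrable, so the $2$-jet of $g$ at $x$ vanishes. Take $\tilde u=\chi u-g$.
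\end{proof}

Let $V_X$ be the space of functions $\sum_{x\in X}P_x(\xi)e^{ix\cdot\xi}$, where the $P_x$ are complex polynomials of degree at most $2$. These are the Fourier symbols of the linear functionals of the $2$-jets on $X$.

\begin{proposition}\label{p:riesz}
Let $\rho\asymp\sigma*\rho_\psi$. If $X_1,\dots,X_r$ have pairwise disjoint shadows and $\ell_j\in V_{X_j}$, then
\[\int\Big|\sum_j\ell_j\Big|^2\rho\asymp\sum_j\int|\ell_j|^2\rho ,\]
with constants independent of $r$ and of the sets $X_j$.
\end{proposition}

\begin{proof}
Each $V_X$ is invariant under translations in $\xi$, and the inequalities are linear in $\rho$. So we may take $\rho=\rho_\psi$. Then $\int|\ell|^2\rho\asymp\|\ell\|^2$, where $\ell$ is viewed as a functional on $\A$.

Lemma~\ref{l:ext}, applied to $X_j$ alone, gives $|\ell_j(u)|\lesssim\|\ell_j\|\,\|u\|_{U_j}$. The upper bound follows by Cauchy--Schwarz. For the lower bound choose $u_j\in\A$ with $\ell_j(u_j)=\|u_j\|_T^2=\|\ell_j\|^2$, and apply the lemma to the function equal to $u_j$ on $U_j$. This gives
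\[\sum\|\ell_j\|^2=\Big(\sum\ell_j\Big)(\tilde u)\lesssim\Big\|\sum\ell_j\Big\|\Big(\sum\|\ell_j\|^2\Big)^{1/2}.\qedhere\]
\end{proof}

\section{Exponential moments}\label{s:bezout}

\subsection{Kac--Rice densities}\label{s:kr}

This subsection applies under the hypotheses of Theorem~\ref{t:gen}. For critical points put $\bff=f$ and $F[u]=\nabla u$. For zeros put $\bff=(f_1,\dots,f_k)$ and $F[u]=u$. Write $F=F[\bff]$.

A non-zero exponential polynomial cannot vanish on a set of positive measure. Hence the $2$-jets of $\bff$ on a finite set $X$ form a non-degenerate Gaussian vector, of dimension $m\asymp\#X$. Let $p_X$ be its density. On the space of $2$-jets at one point, let $G$ be the Lebesgue measure of the subspace $\{F=0\}$, multiplied by the Jacobian $\det(\nabla F\,\nabla F^{T})^{1/2}$. The Kac--Rice density is $\KR(X)=\int p_X\,dG^{\otimes X}$. By \cite[Ch.~6]{AW}, it is the density of the factorial moment measures of $\nu$ when $\nu$ counts points, and of the ordinary moment measures when $k<d$. Put $\mathcal M_n(A)=\int_{A^n}\KR$.

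Let $\eta_X$ be the jet vector multiplied by the inverse square root of its covariance. Write $\gd_\Gamma$ for the centred Gaussian density with covariance $\Gamma$. Changing variables, we obtain positive measures $G_X$ on $\R^m$ such that, for disjoint $X_1,\dots,X_r$,
\begin{equation}\label{e:kr}
\KR(X_1\cup\dots\cup X_r)=\int\gd_\Gamma\;d(G_{X_1}\otimes\dots\otimes G_{X_r}),\qquad\Gamma=\operatorname{Cov}(\eta_{X_1},\dots,\eta_{X_r}).
\end{equation}
Each $G_X$ is even and homogeneous of degree $m$, because the degree of the Jacobian equals the codimension of $\{F=0\}$. Thus
\begin{equation}\label{e:hom}
\int e^{-t|v|^2/2}\,G_X(dv)=(2\pi/t)^{m/2}\,\KR(X)\qquad(t>0).
\end{equation}

\subsection{A B\'ezout bound for conditioned fields}

\begin{proposition}\label{p:bez}
Let $\rho$ be admissible, and let $F=\nabla f$ or $F=(f_1,\dots,f_d)$. For every finite $X$, every $v\in\R^m$ and every finite union $A$ of unit cubes,
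\[\E[\nu(A\setminus X)\mid\eta_X=v]\lesssim|A|+\#X+|v|^2 .\]
\end{proposition}

\begin{proof}
\emph{Step 1: a Hermitian metric.} Let $\Sigma(z)=\E F(z)F(z)^*$. This is the real matrix $\int\xi\xi^Te^{-2y\cdot\xi}\rho$ in the first case, and $I\int e^{-2y\cdot\xi}\rho$ in the second. Give the bundle $T\times\C^d$ the metric $|c|_z=|\Sigma(z)^{-1/2}c|$, and let $\nabla^c$ be its Chern connection. Near $z$ use the holomorphic frame in which $F[u]$ reads
\[F[u]_z(w)=\Sigma(z)^{-1/2}F[u](z+M_zw)\exp\big(\tfrac i2\nabla\varphi(y)\cdot M_zw\big).\]
This is a constant matrix applied to $(u_z(w),\nabla u_z(w))$. The matrix is bounded uniformly in $z$, by Lemma~\ref{l:berg} and because $F_z(0)$ has identity covariance. In this frame the metric is the inverse of $\E F_z(w)F_z(w)^*$. The latter equals $I$ at $w=0$ and has bounded derivatives there, by Cauchy's estimates. So the curvature is bounded, and
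\begin{equation}\label{e:loc}
\E|\nabla^cF(z)|_z^2\lesssim1,\qquad|F[u](z)|_z+|\nabla^cF[u](z)|_z\lesssim\|u\|_{B(z,1)} .
\end{equation}

\emph{Step 2: real and imaginary parts.} For $y\ne0$ put $t_y=\min(1,|y|)$ and
\[J_z[u]=\big(\Sigma(z)^{-1/2}\re F[u](z),\ t_y^{-1}\Sigma(z)^{-1/2}\im F[u](z)\big)\in\R^{2d}.\]
Since $\E F(z)F(z)^T=\Sigma(0)$, the vectors $\re F(z)$ and $\im F(z)$ are independent, with covariances $\frac12(\Sigma(z)\pm\Sigma(0))$. As $\rho$ is even and $\cosh t-1\ge t^2/2$, we have $\Sigma(z)-\Sigma(0)\gtrsim|y|^2\Sigma(0)$. Hence $\Sigma(z)-\Sigma(0)\gtrsim t_y^2\Sigma(z)$. This gives the first of the two bounds
\begin{equation}\label{e:J}
\operatorname{Cov}J_z[\bff]\ge2c_1I,\qquad|J_z[u]|\lesssim\|u\|_{B(z,1)}\quad\text{if $u$ is real on }\R^d,
\end{equation}
where $c_1>0$. The second follows from \eqref{e:loc} when $|y|$ is bounded below. For small $y$ it follows from $\im F[u](x)=0$ and Cauchy's estimates.

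\emph{Step 3: conditioning.} Write $\bff=\sum_{i\le m}(\eta_X)_ie_i+\bff^\circ$, where the $e_i$ are orthonormal in the Cameron--Martin space and $\bff^\circ$ is independent of $\eta_X$. The conditioned field is $u+\bff^\circ$, where $u=\sum v_ie_i$. Put $H=F[u+\bff^\circ]$. Call $q\in\Q$ \emph{bad} if
\[\|u\|_{B(q,2)}^2+\sum_i\|e_i\|^2_{B(q,2)}>\delta ,\]
where $\delta$ is a small constant. By Lemma~\ref{l:berg} there are $O(m+|v|^2)$ bad points.

Suppose that $z\notin\R^d$ lies in $B(q,1)$ with $q$ not bad. For $\delta$ small enough, \eqref{e:J} shows that $(J',J'')=J_z[u+\bff^\circ]$ has covariance at least $c_1I$. It is therefore the sum of a centred Gaussian vector with covariance $c_1I$ and an independent vector. As $|H(z)|_z^2\ge2t_y|J'||J''|$, we get $\E|H(z)|_z^{-s}\le C_st_y^{-s/2}$ for $0<s<2d$. By \eqref{e:loc}, the Gaussian vector $\nabla^cH(z)$ has bounded mean and variance. H\"older's inequality with $s=2d-\frac12$ gives
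\begin{equation}\label{e:ratio}
\E\Big(1+\frac{|\nabla^cH(z)|_z}{|H(z)|_z}\Big)^{2d-1}\lesssim t_y^{-d+1/2}.
\end{equation}
The right side has bounded integral over each unit ball of $T$, since $y$ ranges over a $d$-dimensional space and the metric is comparable to the Euclidean one near $\R^d$.

\emph{Step 4: counting.} At each $z\notin\R^d$, the vector $H(z)$ is non-degenerate in $\R^{2d}$, again by linear independence of exponential polynomials. By Bulinskaya's lemma \cite[Prop.~6.5]{AW}, the non-real zeros of $H$ are almost surely non-degenerate. An analytic set of positive dimension cannot lie in $\R^d$. So all zeros of $H$ in $T$ are isolated, and each has index at least $1$.

We use the Gauss--Bonnet--Chern formula with boundary \cite{BC}. If $O\Subset T$ has smooth boundary and $H$ has no zero on $\partial O$, the sum of the indices of the zeros in $O$ equals $\int_Oc_d+\int_{\partial O}\Pi$. Here $c_d$ is the top Chern form, and the $(2d-1)$-form $\Pi$ is a universal polynomial in the curvature, $H/|H|$ and $\nabla^c(H/|H|)$. By Step 1, $|c_d|\lesssim1$ and $|\Pi|\lesssim(1+|\nabla^cH|/|H|)^{2d-1}$.

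Let $\chi$ be a cutoff of the union of $A$ and the balls $B(q,1)$ with $q$ bad. Apply the formula to $O=\{\chi>t\}$ for almost every $t\in(0,1)$, and integrate in $t$. By the coarea formula, the number of zeros of $H$ in $A$ is at most a constant times
\[\int_T\chi+\int_T|d\chi|\Big(1+\frac{|\nabla^cH|}{|H|}\Big)^{2d-1},\]
with respect to the Riemannian volume. The support of $\chi$ is covered by $O(|A|+m+|v|^2)$ unit balls, and \eqref{e:ratio} holds almost everywhere on the support of $d\chi$. Taking expectations completes the proof.
\end{proof}

\begin{corollary}\label{c:exp}
The measures in Theorems~\ref{t:crit} and~\ref{t:vol} satisfy \eqref{e:exp}.
\end{corollary}

\begin{proof}
Suppose first that $\nu$ counts points. The Kac--Rice formula for the conditioned field gives
\[\int_A\KR(X\cup\{x\})\,dx=\int\E[\nu(A\setminus X)\mid\eta_X=v]\,\gd_I(v)\,G_X(dv).\]
Differentiating \eqref{e:hom} gives $\int|v|^2\gd_I\,dG_X=m\KR(X)$. By Proposition~\ref{p:bez}, it follows that $\mathcal M_{n+1}(A)\le C(|A|+n)\mathcal M_n(A)$. Hence, for $0<t<1/C$,
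\[\E(1+t)^{\nu(A)}=\sum_n\frac{t^n}{n!}\mathcal M_n(A)\le(1-Ct)^{-|A|}.\]
For $k<d$ we use the reduction of \cite{GS}. Add $d-k$ independent copies of $f$, and let $\nu'$ count the common zeros of all $d$ fields. The Kac--Rice formula on the submanifold $\{f_1=\dots=f_k=0\}$ gives $\E[\nu'(A)\mid f_1,\dots,f_k]\ge c\,\nu(A)$. By Jensen's inequality, $\E e^{ct\nu(A)}\le\E e^{t\nu'(A)}$.
\end{proof}

\section{Polymer gases without summability}\label{s:polymer}

In this section $\Q$ is any countable set. Consider a measurable space of \emph{polymers}. Each polymer $a$ has a finite non-empty support $S_a\subset\Q$ and a size $|a|\ge\#S_a$, both measurable in $a$. A family of polymers is \emph{compatible} if their supports are pairwise disjoint.

Fix a bounded convex open set $\Delta\subset\C$ containing $[0,1]$. Suppose that measurable weights $\W(a_1,s_1;\dots;a_r,s_r)$, symmetric in the pairs $(a_j,s_j)$, are given for compatible families and $s_j\in\Delta$. We assume:
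\begin{enumerate}
\item[(W1)] $\W(\emptyset)=1$, and setting $s_j=0$ has the same effect as deleting $(a_j,s_j)$;
\item[(W2)] $\W$ is holomorphic and non-zero on $\Delta^r$, and $|\partial_{s_j}\log\W|\le|a_j|$.
\end{enumerate}
For a complex measure $\mu$ on polymers, put
\[Z(\mu)=\sum_{r\ge0}\frac1{r!}\int_{\text{compatible}}\W(a_1,1;\dots;a_r,1)\,\mu(da_1)\cdots\mu(da_r).\]

\begin{theorem}\label{t:poly}
There is $\varepsilon_0>0$, depending only on $\Delta$, with the following property. On the convex set of measures satisfying
\begin{equation}\label{e:small}
\int e^{5|a|}\,|\mu|(da)<\infty,\qquad\sup_{q\in\Q}\int_{S_a\ni q}e^{5|a|}\,|\mu|(da)\le\varepsilon_0,
\end{equation}
the function $Z$ does not vanish. It has a logarithm with $\log Z(0)=0$ and
\[|\log Z(\mu)-\log Z(\mu')|\le\int e^{3|a|}\,|\mu-\mu'|(da).\]
\end{theorem}

No decay of the interaction is assumed. The proof bounds ratios of partition functions, in the spirit of Dobrushin \cite{Do}. It closes the estimate with a weighted norm of the kind used in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. In this section constants depend only on $\Delta$.

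We may assume that $\Q$ is finite and that sizes are bounded. Indeed, $|\W(a_1,1;\dots;a_r,1)|\le\prod e^{|a_j|}$. So when these truncations are removed, $Z$ converges by dominated convergence and $\log Z$ converges by the asserted Lipschitz bound.

\subsection{States and a difference inequality}

A \emph{state} $\omega$ consists of a vector $\lambda\in\C^\Q$ and a compatible family of \emph{frozen} polymers $(a_j,s_j)$ with $s_j\in\Delta$. Write $\|\lambda\|$ for the supremum norm and $\lambda^S=\prod_{q\in S}\lambda_q$. Define
\[Z(\omega)=\sum_{n\ge0}\frac1{n!}\int\W\big((a_j,s_j)_j;(b_i,1)_{i\le n}\big)\prod_{i\le n}\lambda^{S_{b_i}}\mu(db_i).\]
Here and below, integration is over polymers compatible with each other and with the frozen ones. Thus $Z(\mu)$ corresponds to $\lambda\equiv1$ with nothing frozen. Let $\omega^b$ be the state obtained from $\omega$ by also freezing $(b,1)$. Let $t\omega$ be the state obtained by replacing $\lambda$ with $t\lambda$.

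Consider the states in which one given pair $(a_1,s_1)$ is frozen, possibly among others. A measurable function $H$ of such states is \emph{regular} if:
\begin{itemize}
\item it is holomorphic in $\lambda$ and in the remaining $s_j$;
\item it does not depend on $\lambda_q$ when $q$ lies in a frozen support;
\item freezing $(b,0)$ has the same effect on $H$ as setting $\lambda=0$ on $S_b$.
\end{itemize}
By (W1), $Z$ is regular. Put
\[\mathcal DH(\omega)=\int e^{4|b|}\,|H(\omega^b)-H(\omega)|\,|\mu|(db).\]

\begin{lemma}\label{l:diff}
Assume \eqref{e:small}. If $H$ is regular and $|H|\le M$ on the states with $\|\lambda\|<r'$, then on these states
\[\mathcal DH(\omega)\le\frac{C\varepsilon_0M}{1-\|\lambda\|/r'} .\]
\end{lemma}

\begin{proof}
Take $M=1$. We first show that, for any $b_1,\dots,b_n$ compatible with each other and with the frozen polymers,
\begin{equation}\label{e:fam}
\sum_i|H(\omega^{b_i})-H(\omega)|\le\frac C{1-\|\lambda\|/r'} .
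\end{equation}
Let $Y_i$ be the union of the polydisc of radius $r'$ in $\C^{S_{b_i}}$ and a copy of $\Delta$, glued at their origins. A point $s\in\Delta$ means that $(b_i,s)$ is frozen. Keep all other data of $\omega$ fixed. By regularity, $H$ defines a function on $\prod Y_i$ that is holomorphic on each product of branches. Let $x_i=\lambda|_{S_{b_i}}$ and $y_i=1\in\Delta$.

Let $g$ be a function on $Y_i$, holomorphic on both branches, with $|g|\le1$. Apply the Schwarz--Pick lemma on each branch and add the hyperbolic distances. This gives
\[|g(y_i)-g(x_i)|\le\varrho\,|1-\overline{g(x_i)}g(y_i)|,\qquad\text{where }1-\varrho=c\,(1-\|\lambda\|/r').\]
The last modulus is at most $1-|g(x_i)|^2+|g(y_i)-g(x_i)|$. So $|g(y_i)-g(x_i)|\le2(1-|g(x_i)|)/(1-\varrho)$, and
\[|g(x_i)+\zeta(g(y_i)-g(x_i))|\le1\qquad\text{for complex }|\zeta|\le(1-\varrho)/2 .\]
Apply this linear operation to $H$ in each variable in turn, with parameters $\zeta_1,\dots,\zeta_n$. We obtain a polynomial bounded by $1$ on the polydisc of radius $(1-\varrho)/2$, whose linear part is $\sum\zeta_i(H(\omega^{b_i})-H(\omega))$. Cauchy's inequality on the complex line that aligns the phases of these terms gives \eqref{e:fam}.

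Now take a Poisson process of polymers compatible with the frozen ones, with intensity $\varepsilon_0^{-1}e^{5|b|}|\mu|(db)$. Keep the points that are compatible with all other points. By \eqref{e:small}, a point at $b$ is kept with probability at least $e^{-\#S_b}\ge e^{-|b|}$. Apply \eqref{e:fam} to the kept points and take expectations. Mecke's formula gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{t:poly}}

For $r\in[0,1]$, consider the assertion that, for all states with $\|\lambda\|\le r$,
\begin{equation}\label{e:boot}
Z(\omega)\ne0,\qquad|\partial_{\lambda_q}\log Z(\omega)|\le1,\qquad|\partial_{s_j}\log Z(\omega)|\le2|a_j| .
\end{equation}
We show that it implies the same bounds with $1$ and $2$ replaced by $\frac12$ and $\frac32$.

Let $R_b=Z(\omega^b)/Z(\omega)$. To pass from $\omega$ to $\omega^b$, first move $\lambda|_{S_b}$ to $0$. Then freeze $(b,0)$ and move its parameter to $1$. By \eqref{e:boot}, $|R_b|\le e^{3|b|}$. Therefore
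\begin{equation}\label{e:der}
\partial_{\lambda_q}\log Z(\omega)=\int_{S_b\ni q}\lambda^{S_b\setminus\{q\}}R_b\,\mu(db)
\end{equation}
has modulus at most $\varepsilon_0\le\frac12$.

Next fix a frozen pair $(a_1,s_1)$, and put
\[g=|a_1|^{-1}\partial_{s_1}\log Z,\qquad\dot g=\sum_q\lambda_q\partial_{\lambda_q}g .\]
Both functions are regular. By (W2), $|g|\le1$ when $\lambda=0$, so we may assume $r>0$. From \eqref{e:der},
\[\dot g(\omega)=\int\#S_b\;\lambda^{S_b}R_b\,\big(g(\omega^b)-g(\omega)\big)\,\mu(db).\]
With $u=\|\lambda\|/r$, this gives
\begin{equation}\label{e:gdot}
|\dot g(\omega)|\le u\,\mathcal Dg(\omega).
\end{equation}
Let $\Lambda$ be the least constant such that $|\dot g(\omega)|\le\Lambda u(1-u)^{-1/2}$ for all states with $u<1$. It is finite, by \eqref{e:gdot} and $|g|\le2$. Lemma~\ref{l:diff}, with $r'=r\min(2u,\frac{1+u}2)$, gives
\[\mathcal D\dot g(\omega)\le C\varepsilon_0\Lambda\,u(1-u)^{-3/2}.\]
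We have
\begin{equation}\label{e:int}
g(\omega)=g(0\omega)+\int_0^1\dot g(t\omega)\,\frac{dt}t .
\end{equation}
The function $\omega\mapsto g(0\omega)$ is regular and bounded by $1$ for all $\lambda$. Applying $\mathcal D$ to \eqref{e:int} and using the lemma once more, we get
\[\mathcal Dg(\omega)\le C\varepsilon_0+C\varepsilon_0\Lambda\int_0^1\frac{u\,dt}{(1-tu)^{3/2}}\le C'\varepsilon_0(1+\Lambda)(1-u)^{-1/2}.\]
With \eqref{e:gdot} this yields $\Lambda\le C'\varepsilon_0(1+\Lambda)$. So $\Lambda\le\frac14$ if $\varepsilon_0$ is small. Then \eqref{e:int} gives $|g|\le1+2\Lambda\le\frac32$ for $u<1$, and by continuity for $u=1$. This is the announced improvement.

Assertion \eqref{e:boot} holds for $r=0$, by (W1), (W2) and \eqref{e:small}. Divide $Z(\omega)$ by the weight $\W$ of the frozen family. Because of the truncation, the quotient and its $s_j$-derivatives are polynomials in $\lambda$ whose degrees and coefficients are bounded uniformly over frozen families. Under \eqref{e:boot} the quotient has modulus at least $e^{-\#\Q}$. So the set of $r$ for which \eqref{e:boot} holds is closed, and by the improvement it is also open in $[0,1]$. Hence \eqref{e:boot} holds for $r=1$.

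Finally, along the segment from $\mu$ to $\mu'$, the derivative of $\log Z$ is $\int R_b\,(\mu'-\mu)(db)$, and $|R_b|\le e^{3|b|}$. \qed

\section{Proof of the main results}\label{s:proof}

\subsection{Proof of the general statement: Theorem~\ref{t:gen}}

A uniformly zero-free measure satisfies \eqref{e:exp}: take $h=t\mathbf 1_A$. Conversely, assume \eqref{e:exp}. Then
\begin{equation}\label{e:mom}
\mathcal M_n(A)/n!\le t^{-n}\,\E e^{t\nu(A)}\le C^{n+|A|}.
\end{equation}
Put $w=e^h-1$ if $\nu$ counts points, and $w=h$ otherwise. For small $\|h\|_\infty$, the Kac--Rice formula gives the absolutely convergent series
\begin{equation}\label{e:series}
\E e^{\nu(h)}=\sum_{n\ge0}\frac1{n!}\int w(x_1)\cdots w(x_n)\,\KR(\{x_1,\dots,x_n\})\,dx .
\end{equation}
We write this series as a polymer partition function.

\emph{Step 1: clusters as mixtures of Gaussian weights.} Let $X_1,\dots,X_r$ have disjoint shadows. By Proposition~\ref{p:riesz}, applied to each component of $\bff$, the matrix $\Gamma$ in \eqref{e:kr} satisfies $2\theta I\le\Gamma\le LI$ for fixed constants $\theta,L>0$. Let $(\zeta_1,\dots,\zeta_r)$ be a centred Gaussian vector with covariance $\Gamma'=\Gamma-\theta I$. Since $\gd_\Gamma=\gd_{\theta I}*\gd_{\Gamma'}$,
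\begin{equation}\label{e:conv}
\KR(X_1\cup\dots\cup X_r)=\E\prod_j(G_{X_j}*\gd_{\theta I})(\zeta_j).
\end{equation}
Since $G_X$ is even,
\[(G_X*\gd_{\theta I})(\zeta)=e^{-|\zeta|^2/2\theta}\int\cosh(v\cdot\zeta/\theta)\,\gd_{\theta I}(v)\,G_X(dv).\]
Set $\delta=1/(4L)$, $\tau=(\theta^{-1}+\delta)e^{i\vartheta}$ and $\Theta(x)=\sum_{j\ge0}\frac{2^jj!}{(2j)!}x^j$. Comparing power series gives
\[\cosh(\alpha y)=\int_0^{2\pi}\Theta(\alpha^2/\tau)\,e^{\tau y^2/2}\,\frac{d\vartheta}{2\pi}.\]
We use this with $\alpha=|v|/\theta$ and $y=v\cdot\zeta/|v|$. We obtain
\begin{equation}\label{e:mix}
(G_X*\gd_{\theta I})(\zeta)=\int e^{-\zeta^TB\zeta/2}\,\pi_X(dv,d\vartheta),
\end{equation}
where
\[B=\theta^{-1}I-\tau\frac{vv^T}{|v|^2},\qquad\pi_X(dv,d\vartheta)=\Theta\Big(\frac{|v|^2}{\theta^2\tau}\Big)\gd_{\theta I}(v)\,G_X(dv)\frac{d\vartheta}{2\pi}.\]
The matrix $B$ is complex symmetric, with $\re B\ge-\delta I$ and $\|B\|\le B_0:=2\theta^{-1}+\delta$. The inequality $\binom{2j}j\ge4^j/(2j+1)$ gives $|\Theta(x)|\le(1+|x|)e^{|x|/2}$. Since $\theta|\tau|>1$, the density of $|\pi_X|$ with respect to $G_X\otimes d\vartheta$ is at most $C^me^{-c|v|^2}$. By \eqref{e:hom}, the total variation of $\pi_X$ satisfies
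\begin{equation}\label{e:mass}
\|\pi_X\|\le C^{\#X}\KR(X).
\end{equation}

\emph{Step 2: the polymers.} A polymer is a triple $a=((x_1,\dots,x_n),v,\vartheta)$ in which the $x_i$ are distinct and form a cluster $X$. Its support is $S(X)$, which depends measurably on the $x_i$ because $q\in S(X)$ is an open condition. Its size is $|a|=C_1n$, for a large constant $C_1$. Let $\Delta$ be the open $\delta/B_0$-neighbourhood of $[0,1]$, and set
\[\W(a_1,s_1;\dots;a_r,s_r)=\E\exp\Big(-\frac12\sum_js_j\,\zeta_j^TB_j\zeta_j\Big).\]
Property (W1) holds because the laws of the vectors $(\zeta_j)$ are consistent under taking marginals.

Let $B_s$ be block diagonal with blocks $s_jB_j$. Then $\re B_s\ge-2\delta I$, so the symmetric matrix $Y=I+\Gamma'^{1/2}B_s\Gamma'^{1/2}$ satisfies $\re Y\ge\frac12I$. Hence $\W$ is holomorphic on $\Delta^r$, $\W^2=1/\det Y$, and $\|Y^{-1}\|\le2$. If $B_j$ has order $m_j$, then
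\[|\partial_{s_j}\log\W|=\tfrac12|\operatorname{tr}(Y^{-1}\partial_{s_j}Y)|\le LB_0m_j .\]
(Bounding such traces by operator norms is also the mechanism of the loop vertex expansion \cite{Ri}.) For $C_1$ large, this gives (W2), and Lemma~\ref{l:shadow} gives $|a|\ge\#S_a$.

On polymers with $n$ points define $\mu_w(da)=\frac1{n!}\prod w(x_i)\,dx\;\pi_X(dv,d\vartheta)$. In \eqref{e:series}, split each configuration into its clusters, using Lemma~\ref{l:shadow}, and insert \eqref{e:conv} and \eqref{e:mix}. Fubini's theorem applies because $\E e^{\delta|\zeta|^2/2}<\infty$. The result is
\[\E e^{\nu(h)}=Z(\mu_w).\]

\emph{Step 3: smallness.} Let $X$ be a cluster of $n$ points with $q\in S(X)$. By Lemma~\ref{l:shadow}, its shadow is a connected set of $O(n)$ vertices containing $q$, in a graph of bounded degree. There are at most $C^n$ such sets. Each point of $X$ is within distance $1$ of the shadow. So, given the shadow, $X$ lies in a fixed union of $O(n)$ unit cubes. By \eqref{e:mom},
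\begin{equation}\label{e:count}
\frac1{n!}\int\mathbf 1\{X\text{ is a cluster},\ q\in S(X)\}\,\KR(X)\,dx_1\cdots dx_n\le C^n .
\end{equation}
With \eqref{e:mass}, this gives $\int_{S_a\ni q}e^{5|a|}\,d|\mu_w|\le\sum_{n\ge1}(C\|w\|_\infty)^n$. The sum is at most $\varepsilon_0$ when $\|w\|_\infty\le w_0$, for a small constant $w_0$.

If also $\|w'\|_\infty\le w_0$, then $|\prod w(x_i)-\prod w'(x_i)|\le w_0^{n-1}\sum_i|w-w'|(x_i)$. A cluster that meets a given unit cube has one of boundedly many vertices in its shadow. So, after decreasing $w_0$, \eqref{e:mass} and \eqref{e:count} give
\[\int e^{5|a|}\,d|\mu_w-\mu_{w'}|\lesssim\|w-w'\|_*\lesssim\|h-h'\|_* .\]
Taking $w'=0$ verifies the first condition in \eqref{e:small}. Theorem~\ref{t:poly} now shows that $\nu$ is uniformly zero-free, with $\Psi(h)=\log Z(\mu_w)$. \qed

\subsection{Proof of Theorems~\ref{t:crit} and~\ref{t:vol} and of Corollary~\ref{c:main}}

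An admissible density decays exponentially. So the two theorems follow from Theorem~\ref{t:gen}, with $\sigma=\delta_0$, and Corollary~\ref{c:exp}.

For (i), normalize $\|h_j\|_\infty=1$ for $j\ge2$. The function $\Psi(\sum t_jh_j)$ is a continuous logarithm of a holomorphic function, so it is holomorphic. Its $t_1$-derivative at $t_1=0$ is bounded by $C\|h_1\|_*$ when $|t_2|,\dots,|t_p|\le\varepsilon/p$. Cauchy's inequality bounds the cumulant by $C\|h_1\|_*(p/\varepsilon)^{p-1}$, which gives (i).

By (i), $\log\E e^{t(\nu(A)-\E\nu(A))}\le Ct^2|A|$ for small real $t$. Markov's inequality gives (ii).

For (iii), fix $p$ and let $Q_j=j+[0,1)^d$. For a finitely supported sequence $c$ on $\Z^d$, put $h_c=\sum c_j\mathbf 1_{Q_j}$ and
\[P_p(c)=\kappa(\nu(Q_0),\nu(h_c),\dots,\nu(h_c)),\]
with $p-1$ copies of $\nu(h_c)$. By (i), $P_p$ extends to a continuous polynomial on $c_0(\Z^d)$. By the Bogdanowicz--Pe\l czy\'nski theorem \cite{Di}, such a polynomial is a uniform limit, on the closed unit ball, of polynomials in finitely many coordinates. So $P_p(\mathbf 1_\Lambda)$ has a limit $\gamma_p$ as the finite set $\Lambda$ increases to $\Z^d$. By stationarity, the $p$-th cumulant of $N_R$ equals $\sum_{j\in\Lambda_R}P_p(\mathbf 1_{\Lambda_R-j})$, where $\Lambda_R=\Z^d\cap[0,R)^d$. It is therefore $(\gamma_p+o(1))R^d$. By (i) and dominated convergence, $P(z)=\sum\gamma_pz^p/p!$ near $0$.

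For critical points, $\gamma_2>0$ by \cite[Thm.~1.3]{AGLS}. That theorem requires smoothness, non-degenerate jets, and derivatives of the covariance that tend to zero and have square-integrable local suprema. The last condition follows from $\rho\lesssim e^{-c|\xi|}$ and the Sobolev embedding.

When $\gamma_2>0$, (i) bounds the $p$-th cumulant of $\widetilde N_R$ by $p!/(cR^{d/2})^{p-2}$ for all $p\ge3$ and large $R$. This is the Statulevi\v cius condition. It implies the Berry--Esseen bound and the Cram\'er expansion in (iv), by \cite[Cor.~2.1 and Lemma~2.3]{SS}. Finally, Chernoff's bound and exponential tilting, together with (iii), give the large deviation limit with $I(P'(t))=tP'(t)-P(t)$ for small $t$. This function is analytic and strictly convex because $P''(0)>0$. \qed

\subsection{Examples of admissible densities}\label{s:ex}

Let $\psi(\xi)=g(r)$ with $r=|\xi|$. Split a vector $v$ into its radial component $v_1$ and its tangential part $v'$. Then
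\[\nabla^2\psi[v,v]=g''v_1^2+\frac{g'}r|v'|^2,\qquad\nabla^3\psi[v,v,v]=g'''v_1^3+\frac3r\Big(g''-\frac{g'}r\Big)v_1|v'|^2 .\]
So a smooth radial $\psi$ on $\R^d$ with positive definite Hessian is self-concordant if, for large $r$,
\[|g'''|\lesssim g''/r\qquad\text{and}\qquad r^{-2}\lesssim g''\lesssim g'/r .\]
These conditions hold for $g=ar^\beta-t\log r$ if $\beta>1$, or if $\beta=1$ and $t>0$. We modify $g$ on a bounded interval so that $g'$ extends to a smooth odd function with positive derivative.

For $\beta>1$ we have $\det\nabla^2\psi\asymp r^{d(\beta-2)}$ at infinity, and varying $t\in\R$ gives (a). For $\beta=1$ we have $\det\nabla^2\psi\asymp r^{-d-1}$, which gives (b) with $\gamma=t+(d+1)/2$. The spectral density of $(1+|x|^2)^{-s}$ is a multiple of $|\xi|^{s-d/2}K_{s-d/2}(|\xi|)$, where $K_{s-d/2}$ is the modified Bessel function. For it, $\gamma=s-(d+1)/2$.

Finally, for $t>0$ the function $\psi=-t\log(1-|\xi|^2)$ is self-concordant on the unit ball \cite{NN}, and $\det\nabla^2\psi\asymp(1-|\xi|^2)^{-d-1}$. This gives (c) with $\gamma=t+(d+1)/2$.

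\end{document}
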